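\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Rp}{\mathbb{R}_+^\times}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Fundamental groups of nuclear $C^*$-algebras]{Fundamental groups of simple nuclear $C^*$-algebras with unique trace}
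\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a subgroup of $\Rp$ is the fundamental group of a separable simple nuclear $C^*$-algebra with unique trace if and only if it is Polishable. Every such group is realized by a stably projectionless algebra which satisfies the UCT and has the same Elliott invariant as the stabilized Razak--Jacelon algebra. By contrast, the fundamental group of a $\mathcal{Z}$-stable nuclear algebra satisfying the UCT is either countable or all of $\Rp$. Our algebras are of Villadsen type, and their fundamental groups are read off from the way in which strict comparison fails.
\end{abstract}

\section{Introduction}

The fundamental group $\F(M)$ of a $\mathrm{II}_1$ factor $M$ records which amplifications of $M$ are isomorphic to $M$. Murray and von Neumann \cite{MN} found that it is $\Rp$ for the hyperfinite factor, and asked which other groups occur. Connes \cite{Co} gave the first countable examples, and Popa \cite{Po} obtained all countable groups. Popa and Vaes \cite{PV} realized many uncountable proper subgroups by separable factors. They also noted that the fundamental group of a separable factor must be \emph{Polishable}, that is, it carries a Polish group topology for which the inclusion into $\Rp$ is continuous.

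Nawata and Watatani \cite{NW} carried the invariant over to simple unital $C^*$-algebras with unique trace, where it is countable in the separable case. In \cite{NW2} they realized all countable groups by non-nuclear algebras and raised the realization problem for nuclear ones. Nawata \cite{Na} extended the definition to algebras without projections. He identified $\F(A)$ with the group of constants by which automorphisms of $A\otimes\K$ scale the trace, and showed that it is $\Rp$ for the Razak--Jacelon algebra and for the crossed products of Kishimoto and Kumjian \cite{KK}.

As far as we know, every fundamental group computed so far for a separable nuclear algebra is countable or equal to $\Rp$. There are two reasons to expect nothing else. Classification forces this alternative for $\mathcal{Z}$-stable algebras satisfying the UCT (Remark \ref{rem:Z}). Moreover the factor generated by a nuclear algebra in its tracial representation is injective, so the rigidity theory of von Neumann algebras gives no information.

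In this paper we show that the alternative fails as badly as possible. \emph{The fundamental groups of separable simple nuclear $C^*$-algebras with unique trace are exactly the Polishable subgroups of $\Rp$} (Theorem \ref{thm:main}). In particular, the fundamental group of any separable $\mathrm{II}_1$ factor is also that of a nuclear $C^*$-algebra. All our examples have trivial $K$-theory and satisfy the UCT.

We start from a locally compact space $X$ and a continuous function $c:X\to\Rp$. We construct a non-simple algebra $E$ in which comparison fails over each point $w\in X$ by the amount $c(w)$. Inside $E$ we find a simple subalgebra $A$ with unique trace which is canonical up to isomorphism. Therefore every homeomorphism of $X$ that scales $c$ yields a trace-scaling automorphism of $A$. Conversely, we recover the regular open subsets of $X$, and the supremum of $c$ on each of them, from the Cuntz semigroup of $A$. It then suffices to choose $(X,c)$ so that $c$ takes values in the given group on a comeagre set.

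The use of characteristic classes to obstruct comparison is due to Villadsen \cite{V1,V2}, and a stably projectionless example was given by Tikuisis \cite{Ti}. Local versions of the radius of comparison are used to distinguish AH algebras in \cite{ELN,HP,EN}. There the points at which comparison is tested are traces, whereas we have only one trace and must find the points in the order structure. Our cohomological index is a special case of that of Fadell and Husseini \cite{FH}. The device of obtaining simplicity by adding small faithful summands goes back to Goodearl \cite{Go}.

\section{Cuntz comparison and the Razak--Jacelon algebra}\label{sec:pre}

We say that a simple $C^*$-algebra $A$ has \emph{unique trace} if it has a nonzero densely defined lower semicontinuous trace $\tau$ which is unique up to a scalar. If $A$ is also separable, then by \cite[Section 4]{Na} the fundamental group is invariant under Morita equivalence and
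\[
\F(A)=\{\lambda\in\Rp : (\tau\otimes\mathrm{Tr})\circ\alpha=\lambda\,\tau\otimes\mathrm{Tr}\text{ for some }\alpha\in\Aut(A\otimes\K)\}.
\]

We write $a\precsim b$ for Cuntz subequivalence. The following facts are used without comment. We have $a+b\precsim a\oplus b$. We have $a\precsim b$ if and only if $(a-\eps)_+\precsim b$ for all $\eps>0$. If $\|a-b\|<\eps$, then $(a-\eps-\delta)_+\precsim(b-\delta)_+$ for all $\delta\geq0$.

Let $W$ be the stabilized Razak--Jacelon algebra \cite{Raz,J}, denoted $\mathcal{O}$ in \cite{Na}. It is simple, nuclear and stably projectionless, satisfies the UCT, and has trivial $K$-theory and unique trace $\tau$. We write $d$ for the dimension function of $\tau$. We need the following properties.
\begin{itemize}
\item If $a,b\in W_+$ and $d(a)<d(b)$, then $a\precsim b$.
\item $W$ is the closure of an increasing union of Razak blocks
\[
R=\{f\in C([0,1],M_k): f(0)=\mathrm{diag}(a,\dots,a,0),\ f(1)=\mathrm{diag}(a,\dots,a,a)\text{ for some }a\in M_l\}.
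\]
Each block is non-unital, has trivial $K$-theory and is semiprojective \cite{ELP}, and $\tau$ is bounded on it.
\item There is a continuous action $\sigma$ of $\Rp$ on $W$ with $\tau\circ\sigma_\lambda=\lambda^{-1}\tau$ (\cite{KK,De,Rob}; see also \cite{Na2}).
\item $W$ embeds into the stabilization of every infinite-dimensional UHF algebra, by Robert's classification \cite{Rob}.
\end{itemize}

We also use the following two theorems.

\begin{thm}[{\cite[Theorem 4.6]{To}}]\label{thm:toms}
Let $Y$ be a finite-dimensional compact metrizable space and let $a,b\in C(Y,M_N)_+$. If $\rank a(y)+\frac12\dim Y\leq\rank b(y)$ for all $y$, then $a\precsim b$.
\end{thm}

\begin{thm}[{\cite{DE}, \cite[Theorem 3.4 and Lemma 3.7]{EGLN}}]\label{thm:stable}
Let $B$ be a separable non-unital nuclear $C^*$-algebra which is $KK$-equivalent to $0$. Let $\beta,\gamma:B\to D$ be homomorphisms such that $\beta(b)$ generates $D$ as an ideal for each $b\neq0$. For every finite $F\subset B$ and $\eps>0$ there are $k$ and a unitary $u$ in the unitization of $M_{k+1}(D)$ such that
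\[
\|u(\gamma(b)\oplus\beta(b)^{\oplus k})u^*-0\oplus\beta(b)^{\oplus k}\|<\eps\qquad(b\in F).
\]
\end{thm}

\section{A cohomological index for positive elements}\label{sec:index}

In this section $Y$, $Y'$ and $Z$ are finite-dimensional compact metrizable spaces, and $H^*$ is \v{C}ech cohomology with rational coefficients. Let $x\in C(Y,M_N)_+$. For $y\in Y$, let $x_y\subset\C^N$ be the spectral subspace of $x(y)$ for $[1,\infty)$, that is, the kernel of $(1-x(y))_+$. The set
\[
P(x)=\{(y,\ell)\in Y\times\C P^{N-1}:\ell\subset x_y\}
\]
is compact. Let $\xi$ be its tautological line bundle and put $t=c_1(\xi^*)$.

\begin{Def}
The \emph{index} $\ind(x)$ is the least $r\geq0$ such that $t^r=0$ in $H^*(P(x))$. A continuous map $Y'\to Y$ is \emph{faithful} if $H^*(Z)\to H^*(Z\times_YY')$ is injective for every continuous map $Z\to Y$.
\end{Def}

The index of a projection depends only on its vector bundle. A subbundle of the trivial bundle of rank $r$ has index at most $r$. If $f:Z\to Y$ is continuous and a vector bundle $\mathcal{E}$ over $Z$ embeds into the subspaces $x_{f(z)}$, then $\ind(\mathcal{E})\leq\ind(x)$. Faithful maps are surjective and closed under composition, and pulling back along a faithful map preserves the index.

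Let $F(m,k)$ be the manifold of $m$-tuples $(\ell_1,\dots,\ell_m)$ of orthogonal lines in $\C^k$. Its dimension is at most $2mk$. We also write $\ell_i$ for the associated line bundles and rank one projections.

\begin{lem}\label{lem:amp}
Let $1\leq r\leq m\leq k$ and let $\mu$ be a line bundle over $Z$ with $c_1(\mu)^{r-1}\neq0$. Let $\mu_i$ be its pullback from the $i$th factor of $Z^m$. Then the bundle $\mathcal{E}=\bigoplus_{i=1}^m\mu_i\otimes\ell_i$ over $Z^m\times F(m,k)$ has index at least $rk$.
\end{lem}
\begin{proof}
Put $a_i=c_1(\mu_i)$ and $u_i=c_1(\ell_i)$, and let $Q$ be the orthogonal complement of $\bigoplus_i\ell_i$ in $\C^k$. We have
\[
c(\mathcal{E})^{-1}=\prod_i\sum_{j\geq0}(-a_i)^j(1+u_i)^{-j-1}.
\]
The K\"unneth component of this class in $H^{2r-2}(Z)^{\otimes m}\otimes H^*(F(m,k))$ is $\pm\prod_ia_i^{r-1}\otimes c(Q)^r$. On the Grassmannian of $m$-planes, $c_{k-m}(Q)^m$ is the class of a point. The cohomology of the Grassmannian injects into that of $F(m,k)$, so $c_{k-m}(Q)^r\neq0$. Therefore $c(\mathcal{E})^{-1}$ has a nonzero component in degree $2j$, where $j=m(r-1)+r(k-m)=rk-m$. This component is the push-forward of $t^{j+m-1}$ from the projective bundle of $\mathcal{E}$. Hence $t^{rk-1}\neq0$.
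\end{proof}

\begin{lem}\label{lem:line}
Let $x,x'\in C(Y,M_N)_+$ have index at least $r\geq1$. Then there are maps $f,f':Z\to Y$ and a line bundle $\mu$ over $Z$ with $c_1(\mu)^{r-1}\neq0$ which embeds both into the subspaces $x_{f(z)}$ and into the subspaces $x'_{f'(z)}$.
\end{lem}
\begin{proof}
Let $Z$ be the circle bundle over $P(x)\times P(x')$ of unitary maps $\xi\to\xi'$, and let $\mu$ be the pullback of $\xi$. By the Gysin sequence, it suffices to show that $t^{r-1}$ is not a multiple of $t-t'$.

Choose linear functionals $g$ on $H^{2r-2}(P(x))$ and $g'$ on $H^{2r-2}(P(x'))$ with $g(t^{r-1})=g'(t'^{\,r-1})=1$. Define a functional on $H^{2r-2}(P(x)\times P(x'))$ by
\[
\eta\otimes\eta'\mapsto g(t^{a}\eta)\,g'(t'^{\,b}\eta')\qquad(\deg\eta=2b,\ \deg\eta'=2a,\ a+b=r-1),
\]
and by $0$ on products of odd classes. It takes the same value on $t\eta\otimes\eta'$ and on $\eta\otimes t'\eta'$, and it takes the value $1$ on $t^{r-1}\otimes1$.
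\end{proof}

We shall show that, after a faithful base change, the index is the only obstruction to embedding $x$ into a trivial bundle. We first describe the cohomology of Stiefel manifolds in a suitable form.

For $1\leq\rho\leq r$, let $\Omega_\rho$ be the space of injective linear maps $\C^\rho\to\C^r$. Consider the bundle of nonzero vectors in $\Hom(\xi,\C^r)$ over $\C P^{\rho-1}$. By the Gysin sequence, there is a unique class $\zeta_0$ of degree $2r-1$ on its total space which restricts to the orientation class on the fibres. Write the pullback of $\zeta_0$ under $(\phi,\ell)\mapsto\phi|_\ell$ as
\[
\sum_{i=0}^{\rho-1}z_i\otimes t^i\in H^{2r-1}(\Omega_\rho\times\C P^{\rho-1}).
\]

\begin{lem}\label{lem:stiefel}
The products $z_{i_1}\cdots z_{i_j}$ with $j\geq0$ and $i_1<\dots<i_j$ form a basis of $H^*(\Omega_\rho)$.
\end{lem}
\begin{proof}
We use induction on $\rho$, where $\Omega_0$ is a point. By uniqueness of $\zeta_0$, the classes $z_0,\dots,z_{\rho-2}$ are pulled back along the restriction map $\Omega_\rho\to\Omega_{\rho-1}$. This map is a fibre bundle. One fibre retracts onto the set of maps $\phi_v(\eta,s)=(\eta,sv)$, where $(\eta,s)\in\C^{\rho-1}\oplus\C$ and $v$ runs over the unit sphere $\Sigma$ of $\C^{r-\rho+1}$.

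The coboundary of $\zeta_0$ is the Thom class. So the value of $z_{\rho-1}$ on $\Sigma$ is, up to sign, the algebraic number of zeros of the section $(v,\ell)\mapsto\phi_v|_\ell$, where $v$ now runs over the unit ball. There is exactly one zero, at $v=0$ and $\ell=0\oplus\C$, and it is transverse. The Leray--Hirsch theorem completes the induction.
\end{proof}

\begin{pro}\label{pro:kill}
Let $x\in C(Y,M_N)_+$ have index $r$. Then there is a faithful map $Y'\to Y$ such that the pullback of $(x-1)_+$ is Cuntz subequivalent to a constant projection of rank $r$.
\end{pro}
\begin{proof}
We may assume $r\geq1$. Restriction to a fibre of $P=P(x)$ shows that $\dim x_y\leq r$ for all $y$. Since $P$ is compact, the set
\[
\Omega=\{(y,\phi)\in Y\times\Hom(\C^N,\C^r):\phi\text{ is injective on }x_y\}
\]
is open. Let $p:\Omega\to Y$ be the projection. We claim that there is a class $\omega\in H^{2Nr}_c(\Omega)$ whose integral along the fibres of $p$ is $1\in H^0(Y)$. We work in the derived category of sheaves on $Y$; see \cite[Chapters II and III]{KS}.

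The Euler class $t^r$ of $\Hom(\xi,\C^r)$ vanishes on $P$. Hence the bundle of nonzero vectors carries a class of degree $2r-1$ which restricts to the orientation class on the fibres. Pull it back along $(y,\phi,\ell)\mapsto\phi|_\ell$ to a class $\zeta\in H^{2r-1}(\Omega\times_YP)$.

Let $q_j:P^j\to Y$ be the $j$-fold fibre power of $P$, with $P^0=Y$. Let $\zeta_j$ be the product of the $j$ pullbacks of $\zeta$ to $\Omega\times_YP^j$. Pulling back to this space, multiplying by $\zeta_j$ and integrating along the fibres over $P^j$ defines a morphism
\[
Rp_!\Q[2Nr]\longrightarrow Rq_{j*}\Q[j(2r-1)].
\]
Let $\mathcal{A}_j$ be the direct summand of the right side on which the symmetric group $S_j$ acts by the sign character. We obtain
\[
\Theta:Rp_!\Q[2Nr]\longrightarrow\bigoplus_{j=0}^r\mathcal{A}_j ,
\]
whose component in $\mathcal{A}_0=\Q_Y$ is integration along the fibres.

Fix $y$ and put $\rho=\dim x_y$. The fibre $p^{-1}(y)$ is the product of $\Omega_\rho$ with a vector space. By base change and Poincar\'e duality, the stalk of $\Theta$ at $y$ induces the map
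\[
H_*(\Omega_\rho)\to\bigoplus_j\Lambda^jH^*(\C P^{\rho-1}),\qquad
h\mapsto\sum_j\sum_{i_1,\dots,i_j}\pm\langle z_{i_1}\cdots z_{i_j},h\rangle\,t^{i_1}\otimes\dots\otimes t^{i_j}.
\]
This is bijective by Lemma \ref{lem:stiefel} (trivially so if $\rho=0$). Hence $\Theta$ is an isomorphism, and we take $\omega$ to be the preimage of $1\in H^0(Y,\mathcal{A}_0)$.

The class $\omega$ comes from a relatively compact open subset $\Omega'$ of $\Omega$. Let $Y'$ be the closure of $\Omega'$. For $Z\to Y$ and $\eta\in H^*(Z)$, we recover $\eta$ by pulling it back to $Z\times_Y\Omega'$, multiplying by $\omega$ and integrating along the fibres. So $Y'\to Y$ is faithful. On the compact space $Y'$ the map $\phi$ is bounded below on $x_y$. Thus there is $\kappa>0$ with
\[
\kappa(x-1)_+\leq(x-1)_+^{1/2}\phi^*\phi\,(x-1)_+^{1/2},
\]
and $(x-1)_+\precsim\phi\phi^*\precsim1_r$ over $Y'$.
\end{proof}

\section{Extensions of the Razak--Jacelon algebra}\label{sec:ext}

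We construct even integers $D_n$ and $k_n$ with $D_1=2$ and $D_{n+1}=k_nD_n$, and finite-dimensional compact metrizable spaces $Y_n$, where $Y_1$ is a point. Put
\[
U_n=M_n\otimes M_{D_n},\qquad J_n=C(Y_n,U_n),\qquad V_n=U_n\oplus J_n .
\]
We regard $M_n$ as a corner of $M_{n+1}$, so that $u\mapsto u\otimes1_{k_n}$ embeds $U_n$ into $U_{n+1}$. We shall define embeddings $V_n\to V_{n+1}$ carrying $J_n$ into $J_{n+1}$. As soon as $J_n$ is defined we choose a countable dense subset $\mathcal{X}_n$ of $(J_n)_+$. Step $n$ treats a pair $x,x'\in(J_n)_+$. By a diagonal enumeration, we arrange that every pair of elements of $\bigcup_m\mathcal{X}_m$ is treated at some step.

\emph{Step $n$.} Put $r=\ind(x)$, $r'=\ind(x')$ and $s=\min\{r,r',D_n/2\}$. By two applications of Proposition \ref{pro:kill}, choose a faithful map $Y'\to Y_n$ over which $(x-1)_+$ and $(x'-1)_+$ are subequivalent to constant projections of ranks $r$ and $r'$. If $s\geq1$, apply Lemma \ref{lem:line} to obtain $f,f':Z\to Y'$ and $\mu$ with $c_1(\mu)^{s-1}\neq0$. If $s=0$, let $Z$ be empty. Choose an even $k_n\geq2D_n$ so large that the space
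\[
Y_{n+1}=\big(Y'^{\,D_n}\times F(D_n,k_n)\big)\sqcup\big(Z^{D_n/2}\times F(D_n/2,k_n/2)\big)
\]
satisfies
\begin{equation}\label{eq:dim}
\dim Y_{n+1}\leq(2+1/n)D_{n+1}.
\end{equation}
This is possible because $Y'$ and $Z$ do not depend on $k_n$.

Map the second piece of $Y_{n+1}$ into the first one. To do so, replace each point $z_i$ by the two points $f(z_i)$ and $f'(z_i)$, and each line $\ell_i$ by the two lines $\ell_i\oplus0$ and $0\oplus\ell_i$ in $\C^{k_n/2}\oplus\C^{k_n/2}$. Then every point of $Y_{n+1}$ determines points $y_1,\dots,y_{D_n}$ of $Y'$, hence of $Y_n$, and orthogonal rank one projections $\ell_1,\dots,\ell_{D_n}\in M_{k_n}$. Define $V_n\to V_{n+1}$ by
\begin{equation}\label{eq:map}
(u,g)\longmapsto\Big(u\otimes1,\ \sum_ig(y_i)\otimes\ell_i+u\otimes\big(1-\sum_i\ell_i\big)\Big).
\end{equation}
This completes the step.

Let $U$, $J$ and $V$ be the inductive limits of $U_n$, $J_n$ and $V_n$. They are stable and nuclear, and $U$ is the stabilization of a UHF algebra. Its trace $\tr$ is $D_n^{-1}\mathrm{Tr}$ on $U_n$. The embeddings $u\mapsto(u,u)$ are compatible with \eqref{eq:map}, so $U\subset V$, and $V$ is a split extension of $U$ by the ideal $J$. Let $e_n$ be the unit of $J_n$.

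For $x\in V_+$ put
\[
\nu(x)=\sup_{\eps>0}\ \inf\{\tr(p):p\in U\text{ is a projection and }(x-\eps)_+\precsim p\}.
\]
The function $\nu$ is monotone for $\precsim$, subadditive and lower semicontinuous. On $U_+$ it equals the dimension function $d_{\tr}$.

\begin{pro}\label{pro:V}
(i) $\nu(e_1)=1$.

(ii) Let $0<\delta\leq1/2$, and let $a,a'\in J_+$ satisfy $\nu(a),\nu(a')>\delta$. Then there is a projection $p\in J$ with $p\precsim a$, $p\precsim a'$ and $\nu(p)\geq\delta/2$.
\end{pro}
\begin{proof}
We first show that for a projection $p\in J_n$ and an integer $1\leq r\leq D_n$,
\begin{equation}\label{eq:lower}
\ind(p)\geq r\quad\Longrightarrow\quad\nu(p)\geq r/D_n .
\end{equation}
The pullback of $p$ to $Y'$ still has index at least $r$. Apply Lemma \ref{lem:amp} to the tautological bundle over its projective bundle. By \eqref{eq:map}, the image of $p$ in $J_{n+1}$ has index at least $rk_n$, and $rk_n\leq D_{n+1}$. By induction, its image in $J_m$ has index at least $rD_m/D_n$ for all $m\geq n$. If $p\precsim p'$ for a projection $p'\in U$, then for large $m$ this image embeds into a trivial bundle of rank $D_m\tr(p')$. This proves \eqref{eq:lower}.

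(i) We have $\ind(e_1)=D_1$, and $e_1$ is below the unit of $U_1$, which has trace $1$.

(ii) Choose $\eps>0$ with $\nu((a-\eps)_+),\nu((a'-\eps)_+)>\delta$. Choose $x,x'\in\bigcup_m\mathcal{X}_m$ at distance less than $1/2$ from $2a/\eps$ and $2a'/\eps$. Then
\[
(a-\eps)_+\precsim(x-1)_+,\qquad(x-1/2)_+\precsim a,
\]
and likewise for $a'$ and $x'$. Suppose that this pair is treated at step $n$, and use the notation of that step. By the choice of $Y'$ and by \eqref{eq:map}, $(x-1)_+$ is subequivalent in $V_{n+1}$ to a projection in $U$ of trace $r/D_n$. Hence $r>\delta D_n$, and likewise $r'>\delta D_n$. So $s\geq\delta D_n$.

On the second piece of $Y_{n+1}$, the bundle $\bigoplus_{i\leq D_n/2}\mu_i\otimes\ell_i$ embeds into the spectral subspaces for $[1,\infty)$ of both $x$ and $x'$. Let $p\in J_{n+1}$ be a projection which represents this bundle and vanishes on the first piece. Then $p\precsim(x-1/2)_+\precsim a$, and similarly $p\precsim a'$. Lemma \ref{lem:amp} gives $\ind(p)\geq sk_n/2$. Thus $\nu(p)\geq s/(2D_n)\geq\delta/2$ by \eqref{eq:lower}.
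\end{proof}

From now on, let $X_1$ be a nonempty finite-dimensional second countable locally compact Hausdorff space. Put $X=X_1\times(0,1]$, and let $c:X\to\Rp$ be continuous. Fix an embedding $\psi:W\to U$. After composing it with some $\sigma_\lambda$, we may assume $\tr\circ\psi=\tau$. Define
\[
\iota:W\to C_b(X,V),\qquad\iota(b)(w)=\psi(\sigma_{c(w)}(b)),
\]
and put
\[
I=C_0(X,J),\qquad E=\iota(W)+I\subset C_b(X,V).
\]
Then $E$ is a split extension of $W$ by $I$. Let $q:E\to W$ be the quotient map. Since $I$ is a cone, $E$ is a separable nuclear algebra which satisfies the UCT and has trivial $K$-theory.

We may choose $\sigma$ and $\psi$ to act trivially on a tensor factor $\K$, and we do so. Then $E$ is stable. Direct sums in $W$, $V$ and $E$ are formed with two fixed isometries in the multiplier algebra of this factor, so they commute with $\sigma$, $\iota$ and $q$.

For $x\in E_+$ and $w\in X$ put
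\[
d(x)=d(q(x)),\qquad\nu_w(x)=c(w)\,\nu(x(w)).
\]
Each $\nu_w$ is monotone and subadditive, and $w\mapsto\nu_w(x)$ is lower semicontinuous. We have $\nu_w(\iota(z))=d(z)$ for $z\in W_+$, and $\nu_w(x)\geq d(x)$.

\begin{pro}\label{pro:E}
(i) For $x\in E_+$ and $\eps>0$ there is $x_0\in I_+$ with $x_0\leq x$ and $(x-\eps)_+\precsim x_0\oplus\iota(q(x))$.

(ii) If $x\in I_+$ vanishes outside $\{c\leq s\}$, and $y\in E_+$ satisfies $d(y)>s>0$, then $x\precsim y$.

(iii) For every nonzero $z\in W_+$ there is $\delta>0$ such that $x\precsim\iota(z)$ whenever $x\in E_+$ and $\sup_w\nu_w(x)<\delta$.

(iv) Let $w\in X$ and $0<\delta\leq c(w)/2$. Suppose that $x,x'\in E_+$ satisfy $\nu_w(x)>\delta+d(x)$ and $\nu_w(x')>\delta+d(x')$. Then there is $y\in I_+$ such that $y\precsim x$, $y\precsim x'$, and $y(w)$ is a projection with $\nu_w(y)\geq\delta/2$.
\end{pro}
\begin{proof}
We shall use the following observation. Let $x\in I_+$ vanish outside a compact set $L$, and let $y\in E_+$. If $x|_L\precsim y|_L$ in $C(L,V)$, then $x\precsim y$ in $E$. Indeed, if $v^*yv$ is close to $x$ on $L$, we may replace $v$ by $vx^{1/n}$ for large $n$, and this extends by zero to an element of $I$.

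(i) Choose a positive contraction $h\in I$ with
\[
\|(1-h)^{1/2}(x-\iota(q(x)))(1-h)^{1/2}\|<\eps/2 .
\]
Put $x_0=x^{1/2}hx^{1/2}$ and $x_1=x-x_0$. Then $(x-\eps)_+\precsim x_0\oplus(x_1-\eps/2)_+$. The last summand is equivalent to $((1-h)^{1/2}x(1-h)^{1/2}-\eps/2)_+$, which is subequivalent to $\iota(q(x))$.

(ii) By approximation we may assume that $x$ takes values in some $J_n$ and vanishes outside a compact set $L\subset\{c\leq s\}$. Choose $\eta,\kappa>0$ with $d((y-\eta)_+)\geq(1+\kappa)s$. Increasing $n$, we find $y_1\in C(L,V_n)_+$ with $(y-\eta)_+\precsim y_1\precsim y$ over $L$. The $U_n$-component of $y_1(w)$ then has rank at least $(1+\kappa)D_n$ for all $w\in L$.

Put $\theta_m=\prod_{j=n}^{m-1}D_j/k_j$, which tends to $0$. By \eqref{eq:map}, at every point of $L\times Y_m$ we have
\[
\rank x\leq n\theta_mD_m,\qquad\rank(e_my_1)\geq(1+\kappa)(1-\theta_m)D_m .
\]
By \eqref{eq:dim}, $\limsup_m\dim(L\times Y_m)/(2D_m)\leq1$. So Theorem \ref{thm:toms} gives $x\precsim e_my_1\precsim y$ over $L$ for large $m$, and the observation applies.

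(iii) Choose $\delta>0$ with $(\dim X+2)\delta<d(z)$, and $z_0\in W_+$ with $d(z_0)=\delta$. Let $\sup_w\nu_w(x)<\delta$, so that in particular $d(x)<\delta$. By (i), it suffices to show that $x_0\precsim\iota(z_0)^{\oplus(\dim X+1)}$ for every $x_0\in I_+$ with $x_0\leq x$.

Fix $\eps>0$. For each $w$ we have $\nu(x_0(w))<d_{\tr}(\iota(z_0)(w))$, so $x_0(w)\precsim\iota(z_0)(w)$ by comparison in $U$. Hence $(x_0-\eps)_+\precsim\iota(z_0)$ over a compact neighbourhood of $w$. Cover the compact support of $(x_0-\eps)_+$ by finitely many such neighbourhoods. Take a subordinate partition of unity which splits into $\dim X+1$ families, the members of each family having pairwise disjoint supports. If $h$ is the sum of one family, the observation gives $h(x_0-\eps)_+\precsim\iota(z_0)$. Now add these relations.

(iv) By (i) with small $\eps$, there are $x_0\leq x$ and $x_0'\leq x'$ in $I_+$ with $\nu_w(x_0),\nu_w(x_0')>\delta$. Proposition \ref{pro:V} gives a projection $p\in J$ with $p\precsim x_0(w)$, $p\precsim x_0'(w)$ and $c(w)\nu(p)\geq\delta/2$. As $p$ is a projection, both subequivalences hold over a compact neighbourhood $L$ of $w$. Take $y=hp$, where $h\in C_0(X)_+$ is supported in $L$ and $h(w)=1$.
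\end{proof}

Define the \emph{size} of a map $\gamma$ into $W$ to be the infimum of the numbers $d(z)$ for which the range of $\gamma$ lies in $\overline{zWz}$.

\begin{lem}\label{lem:local}
Every finite subset of $E$ can be approximated arbitrarily well from a non-unital subhomogeneous subalgebra $B\subset E$ with the following properties: $B$ is $KK$-equivalent to $0$, and the homomorphisms $B\to W$ of finite size separate the points of $B$.
\end{lem}
\begin{proof}
It suffices to treat elements of the form $\iota(b)+g$, with $b$ in a Razak block $R\subset W$ and $g\in C_0(O,J_n)$. Here $O=O_1\times(\eta,1]$, with $\eta>0$ and $O_1\subset X_1$ open and relatively compact. Consider the subalgebras
\[
E_m=\{x\in E:e_mx(w)=x(w)e_m\in J_m\text{ for all }w\in\overline{O}\}.
\]
Note that $C_0(O,J_m)$ is an ideal of $E_m$.

For $b\in R$, choose $u_m\in C(\overline{O},U_m)$ converging to $\iota(b)|_{\overline O}$. The function
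\[
(1-e_m)\iota(b)(1-e_m)+e_mu_m-\iota(b)
\]
on $\overline{O}$ takes values in $J$ and tends to $0$ in norm. Extend it to an element of $I$ with the same norm and add $\iota(b)$. We obtain $x_m(b)\in E_m$ with $q(x_m(b))=b$ and $x_m(b)\to\iota(b)$.

Let $\mathcal{D}$ be the algebra of bounded sequences $(x_m)$ with $x_m\in E_m$ and $q(x_m)$ independent of $m$. Let $\mathcal{D}_M$ be the ideal of sequences vanishing for $m>M$. The map $b\mapsto(x_m(b))$ induces a homomorphism $R\to\mathcal{D}/\overline{\bigcup_M\mathcal{D}_M}$. By semiprojectivity it lifts to some $\mathcal{D}/\mathcal{D}_M$. This gives homomorphisms $\iota_m:R\to E_m$, for $m>M$, with $q\circ\iota_m=\id$ and $\iota_m\to\iota$ pointwise. For large $m$ put
\[
B=\iota_m(R)+C_0(O,J_m).
\]
This algebra approximately contains the given elements. It is a split extension of $R$ by a homogeneous cone, so it is non-unital, subhomogeneous and $KK$-equivalent to $0$.

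Let $0\neq x\in B$. If $q(x)\neq0$, the homomorphism $q:B\to R\subset W$ detects $x$. Otherwise $x$ is detected by one of the finite-dimensional representations
\[
\pi_s(b)=(e_mb(w_1,s))(y)\qquad(w_1\in O_1,\ s\in[\eta,1],\ y\in Y_m).
\]
With $w_1$ and $y$ fixed, $\pi_s$ is homotopic to $\pi_\eta$, which factors through $R$. Every finite-dimensional representation of $R$ is a direct summand of a finite sum of point evaluations. Hence some representation $\pi$ of $B$ containing $\pi_s$ is homotopic to $(\mathrm{ev}_{1/2}\circ q)^{\oplus N}$ for some $N$.

For $b\in B$, cut the path $q(b)^{\oplus N}$ at the point $1/2$ and insert this homotopy, run out to $\pi(b)$ and back. After reparametrization this defines a homomorphism $B\to M_N(R)\subset M_N(W)\cong W$. It has finite size and detects $x$.
\end{proof}

\section{Simple subalgebras}\label{sec:core}

For maps $\phi,\phi'$ into $E$ or $W$ and a finite set $S$, write $\phi\sim_{S,\eps}\phi'$ if there is a unitary $u$ in the unitization with $\|u\phi(x)u^*-\phi'(x)\|<\eps$ for all $x\in S$. By stability, direct sums may be rearranged, and zero summands added or removed, without affecting this relation.

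A sequence of completely positive contractions $\gamma_n$ into $W$ is \emph{negligible} if it is asymptotically multiplicative and the size of $\gamma_n$ tends to $0$. For a map $\gamma$ from a subalgebra of $E$ into $W$, put
\[
\gamma^+(x)=x\oplus\iota(\gamma(x)).
\]
A finite set $S\subset E$ is \emph{$\eps$-absorbing} if, for every negligible sequence $\gamma_n:E\to W$, we have $\gamma_n^+\sim_{S,\eps}\id$ for all large $n$. This property is preserved under conjugation by a unitary $u\in\tilde E$, because $(\gamma_n\circ\Ad u)$ is again negligible. Moving the elements of $S$ by at most $\delta$ increases $\eps$ by at most $2\delta$.

\begin{lem}\label{lem:reserve}
For every finite $F\subset E$ and $\eps>0$ there is a completely positive contraction $\beta:E\to W$ of size less than $\eps$ such that $\beta^+(F)$ is $\eps$-absorbing and
\[
\|\beta(xy)-\beta(x)\beta(y)\|<\eps,\qquad\|\beta(x)\|>\|x\|-\eps\qquad(x,y\in F).
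\]
\end{lem}
\begin{proof}
We may assume that $F$ lies in an algebra $B$ as in Lemma \ref{lem:local}. Choose a separating sequence of homomorphisms $\rho_j:B\to W$. Using $\sigma$ and stability, we may assume that $\rho_j(B)\subset\overline{z_jWz_j}$, where the $z_j$ are pairwise orthogonal and $\sum_jd(z_j)\leq1$. Put $\beta_N=\rho_1+\dots+\rho_N$.

We claim that there are arbitrarily large $N$ with the following property. For every negligible sequence $\gamma_n:B\to W$,
\begin{equation}\label{eq:abs}
\beta_N^{\oplus N}\oplus\gamma_n\sim_{F,\eps/2}\beta_N^{\oplus N}\quad\text{for all large }n.
\end{equation}
If not, a diagonal choice gives a negligible sequence $(\gamma_N)$ such that $\beta_N^{\oplus N}\oplus\gamma_N\sim_{F,\eps/2}\beta_N^{\oplus N}$ fails for all large $N$.

Let $D$ be the ideal of $\ell^\infty(W)/c_0(W)$ generated by the constant sequences. The sizes of $\beta_N$ and $\gamma_N$ are bounded. So by comparison in $W$, these sequences define homomorphisms $\beta_\infty,\gamma_\infty:B\to D$. If $b\in B_+$ is nonzero, then $\beta_\infty(b)$ dominates a nonzero constant $\rho_j(b)$, and hence generates $D$. Apply Theorem \ref{thm:stable} and lift the unitary. We obtain $k$ such that $\beta_N^{\oplus k}\oplus\gamma_N\sim_{F,\eps/2}\beta_N^{\oplus k}$ for all large $N$. For $N\geq k$ this is a contradiction.

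Fix $N$ as in the claim, so large that $\|\beta_N(x)\|>\|x\|-\eps/2$ on $F$. For large $\lambda$ the homomorphism $\beta_0=\sigma_\lambda\circ\beta_N^{\oplus N}$ has size less than $\eps$. It still has property \eqref{eq:abs}, since $\sigma_\lambda^{-1}$ preserves negligible sequences. If $(\gamma_n)$ is negligible on $E$, then $(\gamma_n\circ\beta_0^+)$ is negligible on $B$. Therefore
\[
\gamma_n^+\circ\beta_0^+=\beta_0^+\oplus(\iota\circ\gamma_n\circ\beta_0^+)\sim_{F,\eps/2}\beta_0^+
\]
for large $n$. So $\beta_0^+(F)$ is $\eps/2$-absorbing.

By nuclearity of $B$ and Arveson's theorem, there is a completely positive contraction $\Pi:E\to B$ as close as we wish to the identity on $F\cup F\cdot F$. Take $\beta=\beta_0\circ\Pi$.
\end{proof}

\begin{Def}\label{def:core}
Let $\beta_n:E\to W$ be a negligible sequence with $\|\beta_n(x)\|\to\|x\|$ for all $x$. Let $u_n\in\tilde E$ be unitaries, and put $\varphi_n=\Ad u_n\circ\beta_n^+$. The $C^*$-subalgebra
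\[
A=\{a\in E:\varphi_n(a)\to a\}
\]
is called a \emph{core} of $E$ if
\begin{itemize}
\item[(a)] $\mathrm{dist}(\varphi_n(x),A)\to0$ for all $x\in E$;
\item[(b)] every finite subset of $A$ is $\eps$-absorbing for every $\eps>0$.
\end{itemize}
\end{Def}

\begin{pro}\label{pro:exist}
$E$ has a core.
\end{pro}
\begin{proof}
We choose increasing finite sets $F_n$ with dense union, maps $\beta_n$ as in Lemma \ref{lem:reserve} for $(F_n,2^{-n})$, and unitaries $u_n$, such that
\[
\varphi_n(F_n)\subset F_{n+1},\qquad\|\varphi_{n+1}(y)-y\|<2^{-n}\quad(y\in\varphi_n(F_n)).
\]
Suppose that $F_n$ and $\varphi_n$ are given, and choose $F_{n+1}$. Applying Lemma \ref{lem:reserve} to larger and larger sets, with smaller and smaller tolerances, gives a negligible sequence of candidates for $\beta_{n+1}$. As $\varphi_n(F_n)$ is $2^{-n}$-absorbing, a sufficiently late candidate admits a suitable $u_{n+1}$.

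For $x\in F_n$ put $x_n=\varphi_n(x)$ and $x_{m+1}=\varphi_{m+1}(x_m)$. Then $x_m\in\varphi_m(F_m)$, so $\|x_{m+1}-x_m\|<2^{-m}$. The limit $a$ of this sequence satisfies
\[
\|\varphi_{m+1}(a)-a\|\leq\|a-x_m\|+\|x_{m+1}-a\|\to0 .
\]
Thus $a\in A$, and $\|a-\varphi_n(x)\|\leq2^{1-n}$. This proves (a). For large $n$, a given finite subset of $A$ is arbitrarily close to a subset of $\varphi_n(F_n)$, which proves (b).
\end{proof}

Let $A$ be a core. For $x\in E$, choose $a_n\in A$ with $\|a_n-\varphi_n(x)\|\to0$. This defines a homomorphism
\[
\Phi:E\to\ell^\infty(A)/c_0(A)
\]
whose restriction to $A$ is the diagonal embedding. In the terminology of \cite{BS}, the inclusion $A\subset E$ is sequentially split. By applying $\varphi_n$, we see that an approximate polynomial relation among elements of $A$ which has witnesses in $E$ also has witnesses in $A$. In particular, Cuntz comparison of elements of $A$ is the same in $A$ as in $E$.

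\begin{lem}\label{lem:sandwich}
(i) Let $x\in E_+$, $\eps>0$ and $0\neq z\in W_+$. There is $a\in A_+$ with
\[
(x-\eps)_+\precsim a\precsim x\oplus\iota(z).
\]
If $x\precsim b_1$ and $x\precsim b_2$ with $b_1,b_2\in A_+$, we can also arrange that $a\precsim b_1$ and $a\precsim b_2$.

(ii) If $y\in A_+$ and $0<\eps<\|y\|$, there is a nonzero $z\in W_+$ with $(y-\eps)_+\oplus\iota(z)\precsim y$.
\end{lem}
\begin{proof}
(i) Put $\eta=\eps/2$. For large $n$, choose $a_0\in A_+$ with $\|a_0-\varphi_n(x)\|<\eta/2$, and put $a=(a_0-\eta)_+$. Then $(\varphi_n(x)-\eps)_+\precsim a\precsim\varphi_n(x)$. Moreover $\varphi_n(x)$ is unitarily equivalent to $x\oplus\iota(\beta_n(x))$, and $\beta_n(x)\precsim z$ for large $n$. If $\|v^*b_iv-x\|<\eta/2$, then $\|\varphi_n(v)^*b_i\varphi_n(v)-a_0\|<\eta$ for large $n$, whence $a\precsim b_i$.

(ii) For large $n$ we have $(\varphi_n(y)-\eps)_+\precsim y$ and $\|\beta_n(y)\|>\eps$. Take $z=(\beta_n(y)-\eps)_+$.
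\end{proof}

\begin{thm}\label{thm:core}
A core $A$ is a separable simple stable nuclear $C^*$-algebra with unique trace $\tau\circ q|_A$. It is stably projectionless, satisfies the UCT and has trivial $K$-theory.
\end{thm}
\begin{proof}
Nuclearity and the UCT pass together from $E$ to a sequentially split subalgebra, and the inclusion is injective on $K$-theory \cite[Section 2]{BS}. Since $\|\varphi_n(x)\|\geq\|x\|$, we have $A\neq0$.

By \cite{HR}, a separable algebra is stable if and only if, for every positive $a$, there is $v$ with $\|v^*v-a\|$ and $\|v^2\|$ arbitrarily small. This condition passes from $E$ to $A$. By Lemma \ref{lem:sandwich}(ii), $q$ is injective on $A$, so $A$ is stably projectionless.

If $0\neq z\in W_+$, the ideal generated by $\iota(z)$ contains $\iota(W)$, and it contains $I$ by Proposition \ref{pro:E}(ii). Hence, by Lemma \ref{lem:sandwich}(ii), every nonzero positive element of $A$ is full in $E$, and therefore in $A$. So $A$ is simple.

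Clearly $\tau\circ q|_A$ is a nonzero densely defined lower semicontinuous trace. Let $\tau'$ be another one. For a free ultrafilter $\mathcal{U}$, the formula
\[
(a_n)\mapsto\sup_{\eps>0}\lim_{\mathcal{U}}\tau'((a_n-\eps)_+)
\]
defines a lower semicontinuous trace on $\ell^\infty(A)/c_0(A)$. Composing it with $\Phi$, we extend $\tau'$ to a lower semicontinuous trace $\tilde\tau$ on $E$. This trace is densely defined, because it is finite on a full element. In particular $\tilde\tau\circ\iota$ is a multiple of $\tau$.

Let $x\in I_+$ have compact support. By Proposition \ref{pro:E}(ii), there is $z\in W_+$ with $d(z)<\infty$ and $x^{\oplus N}\precsim\iota(z)$ for all $N$. So $\tilde\tau(x)=0$. Thus $\tilde\tau$ vanishes on $I$, and it is a multiple of $\tau\circ q$.
\end{proof}

\begin{thm}\label{thm:unique}
Any two cores $A$ and $A'$ of $E$ are isomorphic by a trace-preserving isomorphism.
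\end{thm}
\begin{proof}
Let $(\varphi'_n)$ be the sequence defining $A'$. Let $T\subset A$ be finite and $\delta>0$. By (b) for $A$ and (a) for $A'$, there is a unitary $u\in\tilde E$ such that every element of $uTu^*$ is within $\delta$ of $A'$.

Suppose in addition that $S\subset T$, and that $v\in\tilde E$ is a unitary such that every element of $vSv^*$ is within $\eps$ of $A'$. For $x\in S$, choose $a',a''\in A'$ with $\|uxu^*-a'\|<\delta$ and $\|vxv^*-a''\|<\eps$. Then $\|vu^*a'uv^*-a''\|<\eps+\delta$. For large $n$, the image of $vu^*$ under the unitization of $\varphi_n'$ is close to a unitary $u'\in\tilde{A'}$, and $\|u'a'u'^*-a''\|<\eps+\delta$. Put $v'=u'u$. Then every element of $v'Tv'^*$ is within $\delta$ of $A'$, and
\[
\|v'xv'^*-vxv^*\|<2\eps+2\delta\qquad(x\in S).
\]
Iterating with summable tolerances, we obtain a homomorphism $\theta:A\to A'$ which is a pointwise limit of inner automorphisms of $E$. In the same way we obtain $\theta':A'\to A$.

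The composition $\theta'\circ\theta$ is a pointwise limit of maps $\Ad u$ with $u\in\tilde E$. Applying $\varphi_n$ to these unitaries shows that it is approximately inner in $A$. Likewise $\theta\circ\theta'$ is approximately inner in $A'$. By Elliott's intertwining argument \cite[Corollary 2.3.4]{Ro}, $\theta$ is approximately unitarily equivalent to an isomorphism. This isomorphism preserves Cuntz classes in $E$, hence $d$, and hence the trace.
\end{proof}

\begin{cor}\label{cor:lower}
Let $A$ be a core of $E$. If $X$ has a homeomorphism $g$ with $c\circ g=\lambda c$, then $\lambda\in\F(A)$.
\end{cor}
\begin{proof}
The formula $\theta(x)=x\circ g$ defines an automorphism of $E$ with $\theta\circ\iota=\iota\circ\sigma_\lambda$ and $q\circ\theta=\sigma_\lambda\circ q$. We have
\[
\theta\circ\beta^+\circ\theta^{-1}=(\sigma_\lambda\circ\beta\circ\theta^{-1})^+ ,
\]
and $\beta\mapsto\sigma_\lambda\circ\beta\circ\theta^{-1}$ permutes the negligible sequences. So $\theta(A)$ is a core. Compose $\theta|_A$ with a trace-preserving isomorphism $\theta(A)\to A$. The result is an automorphism of $A$ which scales the trace by $\lambda^{-1}$.
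\end{proof}

\section{Trace-scaling automorphisms}\label{sec:rigid}

Let $A$ be a core of $E$. Lemma \ref{lem:sandwich}(i), applied to elements of $\iota(W)$, shows that
\begin{equation}\label{eq:flat}
\text{for }0<s<s'\text{ there is }y\in A_+\text{ with }d(y)>s\text{ and }\sup_w\nu_w(y)<s'.
\end{equation}
The following notions refer only to $A$ and its trace.

\begin{Def}
A \emph{germ} is a sequence $\ba=(a_n)$ in $A_+$ such that $d(a_n)\to0$ and, for every nonzero $y\in A_+$, we have $a_n\precsim a_m\oplus y$ whenever $m\geq n$ and $n$ is large.

Two germs $\ba$ and $\bb$ are \emph{disjoint} if the following holds for every nonzero $y\in A_+$ and all large $n$: every $r\in A_+$ with $r\precsim a_n$ and $r\precsim b_n$ satisfies $r\precsim y$.

The \emph{radius} $\rad(\ba)$ is the infimum of the numbers $s>0$ such that every $y\in A_+$ with $d(y)>s$ satisfies $a_n\precsim y$ for all large $n$.
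\end{Def}

Let $\ba$ be a germ. By \eqref{eq:flat}, after discarding finitely many terms there are numbers $\delta_n\to0$ such that $\nu_w(a_n)\leq\nu_w(a_m)+\delta_n$ for all $m\geq n$ and all $w$. Hence
\begin{equation}\label{eq:germ}
\nu_w(\ba):=\lim_n\nu_w(a_n)=\sup_n\big(\nu_w(a_n)-\delta_n\big)
\end{equation}
exists and is lower semicontinuous in $w$. So the set
\[
S(\ba)=\{w\in X:\nu_w(\ba)>0\}
\]
is open.

\begin{pro}\label{pro:germ}
(i) Two germs $\ba$ and $\bb$ are disjoint if and only if $S(\ba)\cap S(\bb)=\emptyset$.

(ii) $\rad(\ba)\leq\sup_{S(\ba)}c$ for every germ $\ba$, where $\sup_\emptyset c=0$.

(iii) For every open $O\subset X$ there is a germ $\ba_O$ with $S(\ba_O)=O$ and $\rad(\ba_O)=\sup_Oc$.
\end{pro}
\begin{proof}
(i) Suppose that $S(\ba)\cap S(\bb)=\emptyset$, and choose $(\delta_n)$ which works for both germs. If $r\precsim a_n$ and $r\precsim b_n$, then $\nu_w(r)\leq\delta_n$ for all $w$ by \eqref{eq:germ}. A nonzero $y\in A_+$ dominates some nonzero $\iota(z)$ by Lemma \ref{lem:sandwich}(ii). So $r\precsim y$ for large $n$, by Proposition \ref{pro:E}(iii).

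Conversely, let $w\in S(\ba)\cap S(\bb)$. Choose $0<\delta\leq c(w)/2$ with $\nu_w(\ba),\nu_w(\bb)>\delta$. For all large $n$, Proposition \ref{pro:E}(iv) applies to $a_n$ and $b_n$. Together with Lemma \ref{lem:sandwich}(i), applied with $\eps<1$, it gives $r\in A_+$ with $r\precsim a_n$, $r\precsim b_n$ and $\nu_w(r)\geq\delta/2$. By \eqref{eq:flat}, there is a fixed nonzero $y\in A_+$ with $\nu_w(y)<\delta/2$, and it dominates none of these elements $r$.

(ii) Let $s>0$ satisfy $c\leq s$ on $S(\ba)$, and let $y\in A_+$ satisfy $d(y)>s$. By Lemma \ref{lem:sandwich}(ii), there are $y_1\in A_+$, $s'>s$ and a nonzero $z\in W_+$ with $d(y_1)>s'$ and $y_1\oplus\iota(z)\precsim y$. Let $h:X\to[0,1]$ be continuous, equal to $1$ on $\{c\leq s\}$ and to $0$ on $\{c\geq s'\}$.

Given $n$ and $\eps$, take $x_0\leq a_n$ as in Proposition \ref{pro:E}(i). Then
\[
(a_n-\eps)_+\precsim hx_0\oplus x_1,\qquad\text{where }x_1=(1-h)x_0\oplus\iota(q(a_n)).
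\]
Proposition \ref{pro:E}(ii) gives $hx_0\precsim y_1$. The function $(1-h)x_0$ vanishes on $S(\ba)$, and $\nu_w(a_n)\leq\delta_n$ for $w\notin S(\ba)$. Hence $\nu_w(x_1)\leq\delta_n+d(a_n)$ for all $w$. By Proposition \ref{pro:E}(iii), $x_1\precsim\iota(z)$ once $n$ is large, independently of $\eps$. So $a_n\precsim y$ for large $n$.

(iii) Let $h\in C_0(X)_+$ be nonzero exactly on $O$, and put $x=he_1\in I$. By Proposition \ref{pro:V}(i), $\nu_w(x)$ is $c(w)$ on $O$ and $0$ elsewhere. Choose nonzero $z_n\in W_+$ with $d(z_n)\to0$. By Lemma \ref{lem:sandwich}(i), choose $a_n\in A_+$ with
\[
(x-2^{-n})_+\precsim a_n\precsim(x-2^{-n-1})_+\oplus\iota(z_n).
\]
Then $d(a_n)\to0$, and $a_n\precsim a_m\oplus\iota(z_n)$ for $m>n$. By Lemma \ref{lem:sandwich}(ii), $\ba_O=(a_n)$ is a germ. Clearly $\nu_w(\ba_O)=\nu_w(x)$, so $S(\ba_O)=O$.

If $w\in O$ and $0<s<c(w)$, then \eqref{eq:flat} gives $y\in A_+$ with $d(y)>s$ and $\nu_w(y)<c(w)$. For large $n$ we then have $a_n\not\precsim y$. Hence $\rad(\ba_O)\geq c(w)$. The reverse inequality is (ii).
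\end{proof}

\begin{thm}\label{thm:upper}
Let $\lambda\in\F(A)$ and let $\Delta\subset\Rp$ be a Borel set. Then $c^{-1}(\Delta)$ is meagre if and only if $c^{-1}(\lambda\Delta)$ is meagre.
\end{thm}
\begin{proof}
Since $A$ is stable, it has an automorphism $\alpha$ with $d\circ\alpha=\lambda d$. This automorphism permutes the germs, preserves disjointness and multiplies radii by $\lambda$. By Proposition \ref{pro:germ}(i), for every germ $\ba$ and every open set $O'$,
\[
S(\alpha\ba)\cap O'=\emptyset\iff S(\ba)\cap S(\alpha^{-1}\ba_{O'})=\emptyset .
\]
Hence $\overline{S(\alpha\ba)}$ depends only on $\overline{S(\ba)}$, and it depends on it monotonically. The same holds for $\alpha^{-1}$. Therefore
\[
\Theta(O)=\mathrm{int}\,\overline{S(\alpha\ba_O)}
\]
defines an order automorphism of the Boolean algebra of regular open subsets of $X$, whose inverse is induced by $\alpha^{-1}$.

By Proposition \ref{pro:germ}(ii) and (iii),
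\[
\lambda\sup_Oc=\rad(\alpha\ba_O)\leq\sup_{\Theta(O)}c .
\]
The same inequality for $\alpha^{-1}$ gives equality. So $\Theta$ maps $\mathrm{int}\{c\leq s\}$, which is the largest regular open set on which $c\leq s$, to $\mathrm{int}\{c\leq\lambda s\}$.

As $X$ is a Baire space, the regular open sets may be identified with the Borel sets modulo meagre sets \cite[Section 8]{Ke}. We have shown that $\Theta[c^{-1}(\Delta)]=[c^{-1}(\lambda\Delta)]$ when $\Delta=(0,s]$. Since $\Theta$ preserves complements and countable suprema, this holds for all Borel sets $\Delta$.
\end{proof}

\section{Fundamental groups}\label{sec:main}

It remains to choose $X$ and $c$. The first step in the next proof is the familiar presentation of an abelian Polish group as a quotient of a weighted $\ell^1$-group; compare \cite{GP}.

\begin{lem}\label{lem:space}
Let $\Gamma\subset\Rp$ be a Polishable subgroup. There are a nonempty second countable locally compact Hausdorff space $X_1$ of dimension at most $2$ and a continuous function $c:X_1\to\Rp$ such that
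\begin{itemize}
\item[(i)] for each $\lambda\in\Gamma$ there is a homeomorphism $g$ of $X_1$ with $c\circ g=\lambda c$;
\item[(ii)] $c^{-1}(\Gamma)$ contains a dense $G_\delta$ set.
\end{itemize}
\end{lem}
\begin{proof}
If $\Gamma$ is trivial, take a point. Otherwise put $\Lambda=\log\Gamma$. The Polish topology of this abelian group is given by a complete invariant metric, and we write $|h|_\Lambda$ for the distance from $h$ to $0$. Adding the usual metric, we may assume $|h|_\Lambda\geq|h|$. Let $(h_n)$ be a dense sequence in $\Lambda\setminus\{0\}$, and put $a_n=|h_n|_\Lambda$. Define
\[
G=\Big\{k\in\mathbb{Z}^{\mathbb{N}}:\|k\|:=\sum_n|k_n|a_n<\infty\Big\},\qquad\chi(k)=\sum_nk_nh_n .
\]
By completeness, $\chi(G)\subset\Lambda$. Given $h\in\Lambda$, we can successively subtract terms $h_n$ so that the $j$th remainder has norm less than $2^{-j}$. Hence $\chi(G)=\Lambda$.

Let $X_1$ be the closure in $\mathbb{Z}^{\mathbb{N}}\times\mathbb{R}^2$ of
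\[
X_0=\{(k,\|k\|,\chi(k)):k\in G\},
\]
and put $c(k,\rho,t)=e^t$. For every $N$, the inequality
\[
\Big|t-\sum_{n\leq N}k_nh_n\Big|\leq\rho-\sum_{n\leq N}|k_n|a_n
\]
holds on $X_0$, and therefore on $X_1$. So a bound on $\rho$ bounds $t$ and each $k_n$, and $X_1$ is locally compact. Letting $N\to\infty$, we obtain $|t-\chi(k)|\leq\rho-\|k\|$ on $X_1$. Thus $X_0$ is the zero set of the nonnegative upper semicontinuous function $\rho-\|k\|$, and it is a dense $G_\delta$ set. This proves (ii).

For $l\in G$, the map
\[
(k,\rho,t)\mapsto\Big(k+l,\ \rho+\sum_n(|k_n+l_n|-|k_n|)a_n,\ t+\chi(l)\Big)
\]
is a homeomorphism of $\mathbb{Z}^{\mathbb{N}}\times\mathbb{R}^2$, because the series converges uniformly. It maps $X_0$ onto itself and multiplies $c$ by $e^{\chi(l)}$. This proves (i).
\end{proof}

\begin{thm}\label{thm:main}
For a subgroup $\Gamma$ of $\Rp$ the following are equivalent.
\begin{itemize}
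\item[(i)] $\Gamma$ is Polishable.
\item[(ii)] $\Gamma=\F(A)$ for a separable simple nuclear $C^*$-algebra $A$ with unique trace.
\item[(iii)] $\Gamma=\F(A)$ for a separable simple stable nuclear $C^*$-algebra $A$ with unique trace which is stably projectionless, satisfies the UCT and has $K_0(A)=K_1(A)=0$.
\end{itemize}
\end{thm}
\begin{proof}
Clearly (iii) implies (ii).

That (ii) implies (i) is proved as in \cite[Proposition 2.1]{PV}. We may assume that $A$ is stable. Let $\tau_A$ be its trace, and fix $a\in A_+$ with $\tau_A(a)=1$. The scaling homomorphism $\alpha\mapsto\tau_A(\alpha(a))$ on the Polish group $\Aut(A)$ is lower semicontinuous. So is its reciprocal $\alpha\mapsto\tau_A(\alpha^{-1}(a))$, and hence it is continuous. Therefore $\F(A)$ is the injective continuous image of a Polish quotient of $\Aut(A)$.

Assume (i). Take $X_1$ and $c$ from Lemma \ref{lem:space}, and regard $c$ as a function on $X=X_1\times(0,1]$. Let $A$ be a core of the corresponding algebra $E$. By Theorem \ref{thm:core}, $A$ has the properties listed in (iii). Corollary \ref{cor:lower} gives $\Gamma\subset\F(A)$.

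Conversely, let $\lambda\in\F(A)$. The group $\Gamma$ is Borel by the Lusin--Souslin theorem, and $c^{-1}(\Gamma)$ is comeagre in $X$. By Theorem \ref{thm:upper}, $c^{-1}(\lambda\Gamma)$ is not meagre, so it meets $c^{-1}(\Gamma)$. Thus $\lambda\Gamma\cap\Gamma\neq\emptyset$, and $\lambda\in\Gamma$.
\end{proof}

\begin{cor}
For every $\mathrm{II}_1$ factor $M$ with separable predual, there is a separable simple nuclear $C^*$-algebra $A$ with unique trace such that $\F(A)=\F(M)$. In particular, every number in $(0,1)$ is the Hausdorff dimension of the fundamental group of such an algebra.
\end{cor}
\begin{proof}
Combine Theorem \ref{thm:main} with \cite[Theorem 1.1 and Proposition 2.1]{PV}.
\end{proof}

\begin{rem}
Let $A$ be as in Theorem \ref{thm:main}(iii), and let $h$ be a nonzero positive element of its Pedersen ideal. Then $\overline{hAh}$ has a unique tracial state, no unbounded trace, and the same fundamental group as $A$. It generates the hyperfinite $\mathrm{II}_1$ factor in its tracial representation. So every Polishable group occurs on the left of the inclusion $\F(A)\subset\F(\pi_\tau(A)'')$ of \cite{Na}, with $\Rp$ on the right.
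\end{rem}

\begin{rem}\label{rem:Z}
By Proposition \ref{pro:germ}(iii), cores do not have strict comparison, so they are not $\mathcal{Z}$-stable. In the presence of the UCT this is unavoidable for uncountable proper subgroups. Indeed, let $A$ be a separable simple nuclear $\mathcal{Z}$-stable algebra with unique trace $\tau_A$ which satisfies the UCT. The countable set $(\tau_A)_*(K_0(A))$ is invariant under $\F(A)$. If this set is nonzero, then $\F(A)$ is countable. If it is zero, then every rescaling of the trace is an automorphism of the Elliott invariant of $A\otimes\K$, and the classification theorem of Gong and Lin \cite{GL} gives $\F(A)=\Rp$.
\end{rem}

\begin{ex}
Let $\Gamma$ be the set of numbers $\exp\big(\sum_nk_n2^{-n^2}\big)$ with $k_n\in\mathbb{Z}$ and $\sum_n|k_n|2^{-n}<\infty$. This is a continuous homomorphic image of a Polish group, so it is Polishable. It is uncountable, and it has Lebesgue measure zero because $|k_n|\leq2^n$ for large $n$. Theorem \ref{thm:main} gives a simple nuclear algebra $A$ with $\F(A)=\Gamma$ whose Elliott invariant is that of $W$, although $\F(W)=\Rp$.
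\end{ex}

\end{document}
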